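\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\kk}{\mathbf k}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Horocycle invariant measures]{Horocycle invariant measures without horizontal saddle connections}
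\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove an analogue of Ratner's measure classification for the horocycle flow on strata of translation surfaces. Let $\mu$ be an ergodic invariant probability measure whose typical surface has no horizontal saddle connection. Then the backward geodesic of almost every surface equidistributes in one affine manifold $\cM$. Unless $\cM$ has both rel and a Forni subspace, $\mu$ is the affine measure of $\cM$ translated by a cohomology class with bounded monodromy. The excluded case does not occur in genus at most three, in the minimal strata, or in the principal strata of quadratic differentials.
\end{abstract}
\maketitle

\section{Introduction}
Let $\cH$ be a connected component of a stratum of translation surfaces of area one. The group $G=\SL_2(\RR)$ acts on $\cH$. Put
\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
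u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad U=\{u_s\},\qquad B=\{a_tu_s\}.
\]
Eskin and Mirzakhani \cite{EM} proved that every ergodic $B$-invariant probability measure is the Lebesgue measure $\lambda_\cM$ of an affine manifold $\cM$. With Mohammadi \cite{EMM} they deduced that orbit closures are affine manifolds. In homogeneous dynamics, Ratner's theorem \cite{Ratner} requires invariance under $U$ alone. Finding its counterpart on $\cH$ is a basic problem of the subject.

Classifications of $U$-invariant measures are known in certain affine manifolds of rank one. See Eskin, Marklof and Morris \cite{EMaMo} for covers of lattice surfaces, Calta and Wortman \cite{CW} and Bainbridge, Smillie and Weiss \cite{BSW} for eigenform loci, and Chaika, Weiss and Ygouf \cite{CWY} for a weak classification in further cases. In rank one, nearby horocycles diverge polynomially. In higher rank they do not, and to our knowledge no classification was available even in $\cH(2)$. Chaika, Smillie and Weiss \cite{CSW} showed that Ratner's theorems on orbit closures and on genericity are false in $\cH(1,1)$. In the positive direction, Forni \cite{Forni2} described the limits of $a_t\mu$ as $t\to+\infty$ outside a set of density zero. Solan \cite{Solan} proved a gap for the critical exponents of non-lattice Veech groups, and proposed it as a step towards equidistribution theorems for unipotent orbits.

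There are two known ways for a $U$-invariant measure not to be affine. The first is a horizontal saddle connection, which $U$ preserves. The second is translation. Write the period coordinates of a surface $q$ as $(x,y)$, with $x,y\in H^1_\rel=H^1(S,\Sigma;\RR)$, and let $q+v$ be the surface with coordinates $(x+v,y)$. This operation commutes with $U$. Suppose that $v$ has a bounded orbit under the monodromy of an affine manifold $\cM$, and let $\cO$ be the closure of this orbit. We denote by
\[
\lambda_{\cM,\cO}\quad\text{the law of }q+v,\quad\text{where $q\sim\lambda_\cM$ and $v$ is Haar distributed in $\cO$.}
\]
This is a $U$-invariant probability measure (see Definition \ref{def: translation}). Let $\pi:H^1_\rel\to H^1$ be the map to absolute cohomology. If $\pi v=0$ then $\cO=\{v\}$, and we get a \emph{real rel translate} of $\lambda_\cM$. In general $\pi v$ lies in the \emph{Forni subspace} $F$ of $\cM$, the part of $H^1$ on which $G$ acts by Hodge isometries.

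Let $Z$ be the space of real rel directions tangent to $\cM$. We call $\cM$ \emph{split} if $Z$ has a flat complement in $\pi^{-1}(F)$. This holds whenever $Z=0$ or $F=0$. Our main result is the following.

\begin{theorem}\label{thm: main}
Let $\mu$ be an ergodic $U$-invariant probability measure on $\cH$ such that $\mu$-almost every surface has no horizontal saddle connection.
\begin{enumerate}
\item There is an affine manifold $\cM$ such that $(a_{-t}p)_{t\ge0}$ equidistributes for $\lambda_\cM$, for $\mu$-almost every $p$.
\item If $\cM$ is split, then $\mu=\lambda_{\cM,\cO}$ for the closure $\cO$ of a bounded monodromy orbit.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor: strata}
Let $\mu$ be as in Theorem \ref{thm: main}.
\begin{enumerate}
\item In $\cH(2)$ the measure $\mu$ is $\SL_2(\RR)$-invariant. In $\cH(1,1)$ it is a real rel translate of an $\SL_2(\RR)$-invariant measure.
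\item We have $\mu=\lambda_{\cM,\cO}$ if the genus is three, if $\cH\subseteq\cH(2g-2)$, or if $\mu$ is carried by the double covers of holomorphic quadratic differentials whose zeros all have odd order.
\end{enumerate}
\end{corollary}

The proof also gives a criterion for a single horocycle to equidistribute.

\begin{corollary}\label{cor: generic}
If $p\in\cM$ and $(a_{-t}p)_{t\ge0}$ equidistributes for $\lambda_\cM$, then so does $(u_sp)_{s\ge0}$. In particular, for every $p\in\cH$, the horocycle through almost every rotation of $p$ equidistributes in $\overline{Gp}$.
\end{corollary}

Two cases are left open. Measures with horizontal saddle connections should be governed by the boundary of $\cH$, and we do not treat them. If $\cM$ is not split, we cannot project $\mu$ to $\cM$ equivariantly, and we obtain only Part (1).

\begin{ques}
When $\cM$ is not split, is $\mu$ still an average of Lebesgue measures on affine subspaces parallel to $\cM$?
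\end{ques}

\subsection{On the proof}
As in \cite{Solan}, the tools are Margulis functions, entropy, and the algebraic hull of the Galois conjugates of the tangent bundle. There, entropy is used to produce $U$-invariance from $a_t$-invariance. Here we start with $U$-invariance, and we follow the measures $a_t\mu$ as $t\to-\infty$.

The functions of \cite{EMM} show that almost every backward geodesic approaches some $\cM$ exponentially fast, and so lies on an unstable leaf that meets $\cM$. We slide $\mu$ along these leaves to a $U$-invariant measure on $\cM$. The main work is to show that this measure is $\lambda_\cM$. By the spectral gap it is enough to show that it has full dimension. This way of finishing is standard, see \cite{LMW,Sanchez}. Full dimension comes from three facts.

First, entropy at a fixed small scale does not decrease with $t$. This plays the role of the subcritical estimates of B\'enard and He \cite{BH}. We prove it by showing that entropy, averaged over scales, is nearly a convex function of the norm used to measure it, while the Hodge norm is a harmonic map.

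Second, at most times in the past the coordinates $x$ and $y$ are nearly independent, in the spirit of \cite{BPS}. Since $x+sy$ has the law of $x$, the measure is then saturated along the span of the values of $y$.

Third, this span cannot be a proper subspace. An entropy count like those in \cite{MT,EM} leads to a closing argument, which makes such a subspace algebraic of small height. The algebraic hull then forces $p$ to be near a torus cover or an eigenform, much as in the dichotomy of \cite{EFW,Solan}. This has small probability.

Finally, we show that the displacement from $\cM$ has bounded monodromy. An expanding component would make $|a\wedge b|^{2\chi}$ a kernel of finite rank on $\RR^2$ for some $0<\chi<1$, which it is not.

\subsection{Structure of the paper}
Section \ref{sec: prelim} collects the results we use. Section \ref{sec: backward} constructs $\cM$ and the projection. Section \ref{sec: nondeg} contains the entropy argument, and Section \ref{sec: end} completes the proofs. A non-concentration estimate is proved in Appendix \ref{app}.

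\section{Notation and preliminaries}\label{sec: prelim}
As usual, we replace $\cH$ by a finite cover that is a manifold and on which the zeros are labeled. Thus $\ker\pi$ is a trivial bundle. The letters $c,C$ denote positive constants.

\begin{definition}[Coordinates and norms]
In period coordinates $u_s(x,y)=(x+sy,y)$ and $a_t(x,y)=(e^tx,e^{-t}y)$. We write $\langle\cdot,\cdot\rangle$ for the symplectic form pulled back to $H^1_\rel$, and $\perp$ for the corresponding orthogonal. The area is $\langle x,y\rangle$, and $T=\RR x+\RR y$ is the tautological plane. Cohomology classes are always transported by the flat connection.

On $H^1_\rel$ and its complexification we use the continuous norm $\|v\|_p=\sup_\gamma|v(\gamma)|/|\int_\gamma\omega|$ of \cite{AGY}, where $\gamma$ ranges over saddle connections. It satisfies $\|v\|_{gp}\le\|g\|\|v\|_p$, and it defines a Finsler metric for which $g$ is $\|g\|^2$-Lipschitz. For $t\geq0$, the map $a_t$ does not lengthen vectors $(0,v)$, and $a_{-t}$ does not lengthen vectors $(v,0)$.

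On $H^1$ we also use the Hodge norm. Identify a Teichm\"uller disc with the upper half plane by $g\mapsto g^{-1}i$. The period map is holomorphic. Hence the Hodge inner product is a harmonic map, with bounded derivative, from the disc to the symmetric space of positive quadratic forms. The logarithm of the Hodge norm of a flat tensor is real analytic, Lipschitz and subharmonic.
\end{definition}

\begin{definition}[Bundles on an affine manifold]
Let $\cM^\circ$ be the complement of the self-intersection locus of $\cM$. Its cone is locally $V\otimes\RR^2$ for a flat bundle $V\subseteq H^1_\rel$. Put
\[
d=\dim V,\qquad Z=V\cap\ker\pi,\qquad W=V\cap T^\perp .
\]
The rank of $\cM$ is $\frac12\dim\pi V$. The bundle $V$ is defined over a totally real number field $\kk$ \cite{Wright,EFW}, and we write $V^\sigma$ for its Galois conjugates.
\end{definition}

By \cite{EM,EMM} there are countably many affine manifolds, every closed $G$-invariant set is a finite union of them, and every $B$-invariant probability measure is a convex combination of the $\lambda_\cM$. Each $\lambda_\cM$ is $U$-ergodic by the Mautner phenomenon.

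\begin{proposition}[Eskin, Mirzakhani and Mohammadi]\label{prop: EMM}
For every proper closed $G$-invariant set $\cN\subset\cH$, possibly empty, there is $f=f_\cN:\cH\to[1,\infty]$ with the following properties.
\begin{enumerate}
\item $f=\infty$ exactly on $\cN$. It is bounded on a set if and only if that set is relatively compact in $\cH\setminus\cN$.
\item $f(gp)\le C\|g\|^Cf(p)$.
\item $\int_0^1f(a_tu_sp)\,ds\le Ce^{-ct}f(p)+C$ for all $t\ge0$.
\item If $\cN\neq\emptyset$, then on each compact subset of $\cH$ we have $f\le C\dist(\cdot,\cN)^{-C}$.
\end{enumerate}
\end{proposition}
This is \cite[Prop.~2.13]{EMM}. Part (3) is stated there for circles, and our form follows by comparing horocycle arcs with circles and iterating. Part (4) is read off from the construction: on a compact set, $f$ is bounded by a finite sum of negative powers of the distances to the sheets of $\cN$.

\begin{theorem}\label{thm: cocycle}
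The following hold over $(\cM,\lambda_\cM)$.
\begin{enumerate}
\item \textup{(\cite{Forni1})} The Lyapunov exponents on $T^\perp$ lie in $(-1,1)$.
\item \textup{(\cite{AEM}, \cite[App.~A]{EM})} There is a flat orthogonal decomposition $H^1=\pi V\oplus F\oplus E$. A nonzero measurable $G$-invariant subbundle of $E$ has a positive exponent and is not isotropic.
\item \textup{(\cite[Thm.~1.2]{EFW}, \cite{Filip})} The algebraic hull of $V^\sigma$ is the group of all automorphisms that preserve $\langle\cdot,\cdot\rangle$, fix $Z^\sigma$ pointwise and, if $\sigma$ is the identity, preserve $T$. There are no zero exponents on $\pi V^\sigma$.
\item \textup{(\cite[Thm.~1.1]{EFW})} The algebraic hull of a flat subbundle of $H^1_\rel$ that does not contain $T$ is the Zariski closure of its monodromy.
\end{enumerate}
\end{theorem}

Let $R$ be a continuous $G$-invariant subquotient of a tensor construction on $H^1_\rel$ over $\cM^\circ$. Let $\chi^+(R)$ be its top exponent, and let $\chi^-(R)$ be the least top exponent of a nonzero measurable $G$-invariant subbundle. The exponents of such a subbundle sum to zero, so $\chi^-(R)\ge0$. We have $\chi^-(E)>0$. Moreover,
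\begin{equation}\label{eq: positive}
\chi^-(R)>0\quad\text{if $R$ is built from one $V^\sigma$ and the hull fixes no vector of $R\setminus0$.}
\end{equation}
Indeed, a minimal invariant subbundle then comes from a nontrivial irreducible representation of the semisimple quotient of the hull. Its top exponent is the highest weight evaluated on the Lyapunov spectrum, which is positive by Part (3).

The next lemma is of Furstenberg--Kifer type; compare \cite{BEW}.

\begin{lemma}\label{lem: exponent}
Let $\theta$ be a $B$-invariant probability measure on $\PP(R)$ that projects to $\lambda_\cM$. Then $\theta$-almost every vector has forward exponent in $[\chi^-(R),\chi^+(R)]$.
\end{lemma}
\begin{proof}
The exponent exists almost everywhere and is at most $\chi^+$. It is $a_t$-invariant, so it is $U$-invariant by the Mautner phenomenon. Suppose it is at most $\chi$ on a set of positive measure. Let $R'_p$ be the space of $w\in R_p$ such that $\limsup\frac1t\log\|w\|_{a_tgp}\le\chi$ for almost every $g\in G$. This is a measurable $G$-invariant subbundle. The condition on $g$ is unchanged under left multiplication by lower triangular matrices, so it can be tested on almost every $u_s$. Hence $R'\ne0$. Its top exponent is at most $\chi$, so $\chi\ge\chi^-$.
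\end{proof}

\begin{definition}[Translation]\label{def: translation}
Suppose that $(a_{-t}p)_{t\ge0}$ equidistributes for an affine measure. By Theorem \ref{thm: cocycle}(1) and subadditivity, $\|e^{-t}w\|_{a_{-t}p}\to0$ for every $w\in y^\perp=\RR y\oplus T^\perp$. So we may define $p+w=a_t(a_{-t}p+e^{-t}w)$, using a large $t$ at which $a_{-t}p$ lies in a fixed compact set. This is the endpoint of a straight path in period coordinates. Hence it does not depend on $t$, and $u_s(p+w)=u_sp+w$. The backward geodesics of $p$ and $p+w$ are asymptotic.
\end{definition}

\section{Backward limits}\label{sec: backward}
In this section $\mu$ is as in Theorem \ref{thm: main}, and $\mu_t=a_t\mu$. We prove the following.

\begin{theorem}\label{thm: projection}
Theorem \ref{thm: main}(1) holds. Suppose moreover that $\pi^{-1}(F)=Z\oplus\tilde F$ with $\tilde F$ flat. Then $\mu$-almost every $p$ can be written, measurably and $U$-equivariantly, as
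\[
p=q+w+v,\qquad q\in\cM,\quad\pi w\in E,\quad v\in\tilde F,
\]
where $w=0$ whenever $\pi w=0$.
\end{theorem}

\subsection{Preliminary results}
\begin{lemma}\label{lem: dichotomy}
For every ergodic $U$-invariant probability measure $\mu$ and every $f=f_\cN$, one of the following holds.
\begin{enumerate}
\item[(a)] $\sup_{t\in\RR}\int f\,d\mu_t<\infty$.
\item[(b)] For some $c'>0$, almost surely $f(a_{-t}p)\ge e^{c't}$ for all large $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c$ be as in Proposition \ref{prop: EMM}(3), and let $\mathcal E_k$ be the event $f(a_{-k}p)\le e^{ck/2}$.

Suppose that $\mu(\mathcal E_k)\ge\varepsilon$ for infinitely many $k$, and fix $t$. Restrict $\mu_{-k}$ to $\{f\le e^{ck/2}\}$, and average its images under $a_{t+k}u_s$ over $s\in[0,1]$. The resulting measure is at most $\mu_t$ and has mass at least $\varepsilon$. For large $k$ the mean of $f$ for it is at most $2C$, and it is asymptotically $U$-invariant. By ergodicity, the densities subconverge weakly in $L^\infty(\mu_t)$ to a positive constant. So $\int f\,d\mu_t\le2C$.

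Now suppose that $\mu(\mathcal E_k)\to0$. For $k/4\le l\le k/2$, $U$-invariance and Proposition \ref{prop: EMM} give $\int_{\mathcal E_k}f(a_{-l}p)\,d\mu\le C$. Hence $\mu(\mathcal E_k\setminus\mathcal E_l)\le Ce^{-ck/8}$. By Borel--Cantelli, almost surely for large $k$ the event $\mathcal E_k$ implies all these $\mathcal E_l$. So if $\mathcal E_k$ occurs infinitely often, it occurs for all large $k$. This has probability zero, and (b) follows.
\end{proof}

\begin{lemma}\label{lem: empirical}
Let $\nu$ be a $U$-invariant probability measure on a manifold with a smooth $B$-action. For $\nu$-almost every $z$, all limit points of $\frac1n\int_0^n\delta_{a_{-t}z}\,dt$ are $B$-invariant.
\end{lemma}
\begin{proof}
We follow \cite{CE}. For $\varphi\in C_c^\infty$ and $s\in\RR$, put $D_t=\varphi(u_sa_{-t}z)-\varphi(a_{-t}z)$. This is a coboundary for $u_{se^{2t}}$, and for $t'>t$ that map changes $D_{t'}$ by $O(e^{-2(t'-t)})$. So $\int D_tD_{t'}\,d\nu=O(e^{-2|t-t'|})$, and the averages of $D_t$ tend to zero almost surely.
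\end{proof}

\subsection{Proof of Theorem \ref{thm: projection}}
By Minsky and Weiss \cite{MW}, there is a compact set in which every horocycle without horizontal saddle connections spends at least half of its time. This applies to each $\mu_t$, so (a) holds for $\cN=\emptyset$. Let $\cM$ be an affine manifold of least dimension that satisfies (b), or $\cM=\cH$ if there is none. Every affine $\cN\subsetneq\cM$ satisfies (a).

\begin{claim}
Almost every backward geodesic equidistributes for $\lambda_\cM$.
\end{claim}
\begin{proof}
The limit points of the empirical measures are $B$-invariant and carried by $\cM$. It remains to show that no mass goes to infinity or to an affine $\cN\subsetneq\cM$. Let $f=f_\cN$. Given $\kappa\in(0,1)$, choose $\tau$ with $\int_0^1f(a_\tau u_sp)\,ds\le\kappa f(p)+C$; here $C$ does not depend on $\kappa$. Let $p_0\sim\mu_{-k\tau}$ and $p_l=a_\tau u_{s_l}p_{l-1}$, with the $s_l$ independent and uniform in $[0,1]$. Then
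\[
f(p_l)\prod_{i<l}\frac{f(p_i)}{\kappa f(p_i)+C}
\]
is a supermartingale. So the probability that $f(p_i)>C/\kappa$ for at least $\varepsilon k$ indices $i<k$ is $O((1+C)^k(2\kappa)^{\varepsilon k})$. This is summable when $\kappa$ is small. The walk stays within a bounded element of $U$ from the geodesic through $u_sp_0$, where $s=\sum s_le^{-2(l-1)\tau}$, and $u_sp_0\sim\mu_{-k\tau}$. By Borel--Cantelli, almost every backward geodesic spends all but a proportion $\varepsilon$ of its time in a compact subset of $\cH\setminus\cN$.
\end{proof}

If $\cM=\cH$ we take $q=p$. Otherwise fix a small chart in which $\cM$ is a single linear sheet. For almost every $p$ there are times $t_k\to\infty$, with $t_{k+1}-t_k=o(t_k)$, at which $a_{-t_k}p$ lies in a fixed compact part of this chart. By (b) and Proposition \ref{prop: EMM}(4), it is within $e^{-ct_k}$ of a point $q_k$ of the sheet. The point $a_{t_k-t_{k+1}}q_k\in\cM$ is within $e^{-ct_k+o(t_k)}$ of $a_{-t_{k+1}}p$, so it lies on the sheet as well. Therefore transport from time $-t_k$ to time $-t_{k+1}$ agrees with transport along a loop in $\cM$. In this way $V$, $E$, $F$ and $\tilde F$ define subspaces of the cohomology of $p$.

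The distance from $e^ty$ to $V$ in the norm at $a_{-t}p$ is nondecreasing in $t$, and it tends to zero along $t_k$. Hence $y\in V$. Looking in the chart at time $-t_k$ for large $k$, we find that for $w'\in y^\perp$,
\[
p-w'\in\cM\iff x-w'\in V.
\]
So our subspaces are the ones transported from any point of $\cM$ on the leaf $p+y^\perp$. In particular they are $U$-equivariant. We may choose $w'$ with $\pi w'=w_E+w_F\in E\oplus F$, and then $w'$ is unique modulo $Z$.

The vector $w_E$ is $U$-equivariant. If it is nonzero, apply Lemma \ref{lem: empirical} to the law of $(p,[w_E])$. The limit measures lie on $\PP(E)$ and project to $\lambda_\cM$. By Lemma \ref{lem: exponent}, the norm of $w_E$ at $a_{-t}p$ decays exponentially. Take its lifts of least norm to $H^1_\rel$ at the times $-t_k$. Consecutive lifts differ by exponentially small elements of $\ker\pi$, so they converge. The limit $w$ is the unique lift of $w_E$ with $\|w\|_{a_{-t}p}\to0$. Finally $w'-w\in Z\oplus\tilde F$, and there is a unique choice of $w'$ for which $v=w'-w$ lies in $\tilde F$. Put $q=p-w'$. All the choices are canonical, hence $U$-equivariant. \qed

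\section{Non-degenerate measures}\label{sec: nondeg}
Call a $U$-invariant probability measure $\mu$ on $\cM$ \emph{non-degenerate} if, for every closed $G$-invariant $\cN\subsetneq\cM$, the family $(a_t\mu)_{t\in\RR}$ is tight on $\cM\setminus\cN$. This section is devoted to the following theorem.

\begin{theorem}\label{thm: nondeg}
The only non-degenerate measure on $\cM$ is $\lambda_\cM$.
\end{theorem}

\subsection{Preliminary results}
Fix a non-degenerate $\mu$.

\begin{lemma}\label{lem: growth}
Let $t_i\in\RR$, $n_i\to\infty$ and $r_i=e^{-o(n_i)}\le1$. Let $p\sim a_{t_i}\mu$, let $w\in R_p\setminus0$ be random, and let $s$ be uniform in $[0,r_i]$ and independent of $(p,w)$. Then with probability tending to one,
\[
\chi^-(R)-o(1)\le\frac1{n_i}\log\frac{\|w\|_{a_{n_i}u_sp}}{\|w\|_p}\le\chi^+(R)+o(1).
\]
\end{lemma}
\begin{proof}
Take $t$ uniform in $[0,n_i]$. The laws of $a_tu_s(p,[w])$ subconverge to a $B$-invariant probability measure $\theta$, which projects to $\lambda_\cM$ by non-degeneracy. Suppose that one of the inequalities fails by $\varepsilon$ on events of probability $\varepsilon$. Conditioning on these events gives an $a_t$-invariant limit $\theta'\le\theta/\varepsilon$ whose mean exponent is outside $[\chi^-,\chi^+]$. This contradicts Lemma \ref{lem: exponent}.
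\end{proof}

Suppose that $\kk=\QQ$. If the rank is at least two, let $\Lambda$ be the integer vectors in the primitive part of $\bigwedge^2\pi V$. The \emph{label} of $v\in\Lambda$ is the value at $v$ of the quadratic form induced by $\langle\cdot,\cdot\rangle$. If the rank is one, let $\Lambda$ be the integer vectors in $V^*$, with label $v|_Z$. In both cases $\Lambda\otimes\RR$ is the sum of the vectors fixed by the hull and an invariant complement. Let $v^\perp$ be the component of $v$ in the complement, measured in the Hodge norm. The following is proved in Appendix \ref{app}.

\begin{proposition}\label{prop: isolation}
There are $C,\delta>0$ such that for every label, every $t$ and every $\rho>0$,
\[
a_t\mu\{p:\text{some $v\in\Lambda\setminus0$ with this label has }\|v^\perp\|_p<\rho\}\le C\rho^\delta.
\]
\end{proposition}

We now thicken $\mu$. From here on, $p$ is the image of a $\mu$-random point under $\operatorname{diag}(e^a,e^b)$, with $(a,b)$ independent and uniform in $[0,1]^2$, and $p_t=a_tp$. The law of $p$ is a $U$-invariant measure on the cone over $\cM$. Its projection to $\cM$ is an average of measures $a_t\mu$, so the two results above apply to it.

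\begin{definition}[Cells]
A \emph{cell system} is a finite family of disjoint convex sets in charts of the cone over $\cM^\circ$, with relatively compact union $K$, together with a number $\varrho>0$. Each cell must have diameter at most $\varrho$ in the norm at one of its points. The ball of radius $10\varrho$ about that point must be a chart on which the norms vary by a factor at most $2$. Every compact set is covered by a cell system, because transition maps are linear.

In each chart fix a basis of $V$ defined over $\kk$ that extends one fixed basis of $Z$. Let $x_t,y_t\in\RR^d$ be the coordinates of $p_t$. Let $X_t^m$ consist of the cell of $p_t$ and the cube of side $e^{-m}$ containing $x_t$. Define $Y^m_t$, $\bar X_t^m$ and $\bar Y_t^m$ in the same way from $y_t$, $x_t/|x_t|$ and $y_t/|y_t|$. Let $A_{t,t+n}$ consist of the cells at the two times and the transport matrix $A$, so that
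\[
x_{t+n}=e^nAx_t,\qquad y_{t+n}=e^{-n}Ay_t.
\]
Each variable takes a dummy value when a relevant point is outside $K$.
\end{definition}

We write $H$ and $I$ for Shannon entropy and mutual information. The matrices $A^{\pm1}$ have denominators at most $C_K$, and all their conjugates have norm at most $C_Ke^n$. So $A_{t,t+n}$ takes at most $C_Ke^{Cn}$ values.

\begin{claim}\label{claim: matrix}
Let $n$ be large. Consider two points $(x,y)$, $(x',y')$ of one cell whose images under $a_n$ lie in one cell, with transport matrices $A,A'$. Then $A=A'$ in each of the following cases.
\begin{enumerate}
\item $|x-x'|\le e^{-3n}$.
\item $|e^{-n}A(y+v)-e^{-n}A'(y'+v')|\le e^{-3n}$ for some $v,v'$ of norm at most $\varrho$.
\end{enumerate}
\end{claim}
\begin{proof}
In case (1), $a_n$ maps the segment between the points to a path of length at most $3\varrho$. This path stays in the chart, so the transports agree. In case (2), replacing $y,y'$ by $y+v,y'+v'$ does not change the matrices, for the same reason. Now join the two images by a segment and apply $a_{-n}$.
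\end{proof}

\subsection{Entropy does not decrease}
Put $D(t,m)=2dm-H(X_t^m,Y_t^m)$. Up to $O_K(1)$ it is nonnegative and nondecreasing in $m$.

\begin{proposition}\label{prop: monotone}
Let $\xi,\varepsilon>0$. If $K$ is large enough, and $\alpha$ is large in terms of the cell system, then $D(0,\alpha)\le D(t,2\alpha)+\varepsilon\alpha$ for all $t\in[-\xi\alpha,0]$.
\end{proposition}

For a bounded random vector $\zeta$ and a positive quadratic form $S$, let $N_S$ be an independent Gaussian with covariance $S^{-1}$. Put
\[
\cI(S)=I(\zeta;\zeta+N_S),\qquad\bar\cI(S)=\frac1\alpha\int_\alpha^{2\alpha}\cI(e^{2\beta}S)\,d\beta.
\]
Up to a constant depending only on the dimension, $\cI(S)$ is the entropy of $\zeta$ for a tiling by $S$-unit cubes.

\begin{lemma}\label{lem: convex}
On the symmetric space of positive forms, the Hessian of $\bar\cI$ is at least $-C/\alpha$.
\end{lemma}
\begin{proof}
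Let $\Sigma$ be the covariance of $\zeta$ given $\zeta+N_S$. By \cite{PV,PP}, the derivatives in a direction $\dot S$ are
\[
\dot\cI=\tfrac12\EE\tr(\Sigma\dot S),\qquad(\EE\Sigma)^{\textstyle\cdot}=-\EE(\Sigma\dot S\Sigma).
\]
In suitable coordinates a geodesic is $e^{2tM}$ with $M$ symmetric. Let $\Sigma_\beta$ be $e^{2\beta}\Sigma$ at $S=e^{2\beta}\mathrm{Id}$, so that $0\le\EE\Sigma_\beta\le\mathrm{Id}$. At $t=0$,
\begin{align*}
\partial_t^2\,\cI(e^{2\beta+2tM})&=2\EE\tr(\Sigma_\beta M^2)-2\EE\tr(\Sigma_\beta M\Sigma_\beta M),\\
\partial_\beta\,\EE\tr(\Sigma_\beta M^2)&=2\EE\tr(\Sigma_\beta M^2)-2\EE\tr(\Sigma_\beta^2M^2).
\end{align*}
The first line exceeds the second by $\EE\|\Sigma_\beta M-M\Sigma_\beta\|_{\rm HS}^2\geq0$. The average of the second line over $\beta$ is at least $-\tr(M^2)/\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: monotone}]
Let $b=\varepsilon'\alpha$ with $\varepsilon'$ small. Let $h(t,\beta)$ be the entropy of $(X_t^\beta,Y_t^\beta)$ when the $Z$-coordinates are recorded only to precision $e^{b-\beta}$. This changes the entropy by $O(b)$. Let $\bar h(t)$ be the average over $\beta\in[\alpha,2\alpha]$. It suffices to show, for any given $\varepsilon''>0$, that
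\begin{equation}\label{eq: step}
\bar h(t+\tau)\ge\bar h(t)-\varepsilon''\alpha\qquad(0<\tau\le b),
\end{equation}
and to apply this $\lceil\xi/\varepsilon'\rceil$ times.

Condition on $Q=(X_t^{\alpha/2},Y_t^{\alpha/2})$. Fix a point $p_Q$ in the atom, and let $\zeta\in V\otimes\RR^2$ be the displacement from $p_Q$ to $p_t$. Write $\cI_Q$ for the corresponding function, with $\cI_Q=0$ for the dummy value. Let $\pi_Z$ be the coordinate projection to $Z$. For $g\in G$ put
\[
S_g(\zeta)=\|(\pi\otimes g)\zeta\|_{\mathrm{Hodge},\,gp_Q}^2+e^{-2b}|(\pi_Z\otimes g)\zeta|^2 .
\]
Then $\bar h(t)=H(Q)+\EE\bar\cI_Q(S_e)+O_K(1)$.

View $S_g$ as a form on $(H^1\oplus Z)\otimes\RR^2$. Direct sums and tensor products are totally geodesic, so $g\mapsto S_g$ is harmonic on the half plane, with bounded derivative. By Lemma \ref{lem: convex}, the hyperbolic Laplacian of $\bar\cI_Q(S_g)$ is at least $-C/\alpha$. This function grows at most linearly in the hyperbolic distance. Subtract $(C/\alpha)\log\operatorname{Im}z$ and apply the Poisson inequality in $\{\operatorname{Im}z>e^{-2\tau}\}$. We get
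\begin{equation}\label{eq: poisson}
\int\bar\cI_Q(S_{a_\tau u_s})\,d\omega(s)\ge\bar\cI_Q(S_e)-C,
\end{equation}
where $\omega$ is a Cauchy distribution of width at most one.

Let $g=a_\tau u_s$ with $|s|\le s_0$. Then $gp_t$ has the law of $p_{t+\tau}$. Take two points of $K$ whose images under $g$ lie in $K$, in one atom of the partition defining $h(t+\tau,\beta)$. The points are within $Ce^{b+2\tau-\beta}<e^{-\alpha/2}$ of each other, so the atom leaves boundedly many choices for $Q$. If $Q$ is the same, their difference has $S_g$-length $O(e^{-\beta})$. Indeed, transport is trivial on $Z$, and the absolute part of the difference contributes $O(e^{\tau-\beta})=O(e^{b-\beta})$ to the $Z$-coordinates. Hence
\[
\bar h(t+\tau)\ge H(Q)+\EE\bar\cI_Q(S_g)-C\alpha\sup_{t'}\PP(p_{t'}\notin K)-O_{K,s_0}(1).
\]
The range $|s|>s_0$ contributes $O(\alpha/s_0+1)$ to \eqref{eq: poisson}. Choosing $s_0$, $K$ and $\alpha$ large, in this order, gives \eqref{eq: step}.
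\end{proof}

\subsection{Times at which $x$ and $y$ are independent}
For each $i\ge1$, choose a cell system $K_i$ that misses probability at most $1/i$ at all times, and to which Proposition \ref{prop: monotone} applies with $\xi=2^{i+1}i^{3/2}$ and $\varepsilon=1/i$. Let $n_0$ be very large in terms of $i$ and $K_i$, and put $n_1=i2^in_0$. Let $\bar H(n)\in[0,C]$ be the average of $H(A_{t,t+n})/n$ over $t\in[-2n_1,-n_1]$. For some $n=2^ln_0$ with $0\le l<i$ we have $\bar H(n)-\bar H(2n)\le C/i$. When $p_t\in K_i$, the variables $A_{t-n,t}$ and $A_{t,t+n}$ determine $A_{t-n,t+n}$. Hence
\[
I(A_{t-n,t};A_{t,t+n})\le H(A_{t-n,t})+H(A_{t,t+n})-H(A_{t-n,t+n})+Cn/i.
\]
The average of the right side is $O(n/i)$, also after shifting $t$ by at most $n$. Put $\alpha=\alpha_i=n/\sqrt i$. Sum the inequality over a slowly growing set of rational shifts. We find $t_i\in[-2n_1,-n_1]$ such that, for each fixed $\tau\in\QQ$, the left side at $t=t_i+\tau\alpha$ is $o(\alpha)$. Moreover
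\begin{equation}\label{eq: transfer}
D(0,\alpha)\le D(t_i,2\alpha)+o(\alpha).
\end{equation}

From now on $i\to\infty$, and we pass to subsequences freely. A subscript $\tau\in\QQ$ refers to the time $t_i+\tau\alpha$. Constants depending on $K_i$ are $e^{o(\alpha)}$. We write \emph{whp} for ``with probability tending to one''. A horocycle arc of length one changes cells at most $C_{K_i}$ times. So there is $r=e^{-o(\alpha)}$, as small as we wish in terms of $K_i$, such that whp $u_sp_\tau$ stays in one cell for $|s|\le r$. Consequently, Lemma \ref{lem: growth} applies with $s=0$ to any vector that is determined by the cell and by $y_\tau$, and to its components in a $G$-invariant splitting.

Apply the upper bound of that lemma to bases of $W$ and $W^*$, and use Theorem \ref{thm: cocycle}(1). For $A=A_{t,t+n}$ with $n/\alpha$ bounded below, we get that whp, for all unit vectors $v$,
\begin{equation}\label{eq: rank one}
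\begin{aligned}
e^{-n}Av&=\frac{\langle x_t,v\rangle}{\langle x_t,y_t\rangle}\,y_{t+n}+O(e^{-cn}),\\
e^{-n}A^{-1}v&=\frac{\langle v,y_{t+n}\rangle}{\langle x_t,y_t\rangle}\,x_t+O(e^{-cn}).
\end{aligned}
\end{equation}

\begin{claim}\label{claim: independent}
For fixed $\tau<\tau'$ and $m=a\alpha$ with $a>0$ fixed,
\[
H(X^m_\tau,Y^m_\tau)=H(\bar X^m_\tau)+H(\bar Y^m_\tau)+2m+o(\alpha),\qquad
I(X^m_\tau,A_{\tau,\tau'};Y^m_\tau)=o(\alpha).
\]
\end{claim}
\begin{proof}
Use \eqref{eq: rank one} with $n=\sqrt i\,\alpha$. Whp the past matrix determines $\bar Y$ and the future matrix determines $\bar X$, up to boundedly many choices. So $I(\bar X;\bar Y)=o(\alpha)$. Given the point before thickening, $(X,Y)$ has entropy $2m-o(\alpha)$ and $(\bar X,\bar Y)$ has entropy $o(\alpha)$. Thus $H(X,Y)\ge H(\bar X,\bar Y)+2m-o(\alpha)$. Also $H(X)\le H(\bar X)+m+o(\alpha)$, and likewise for $Y$. This gives the first formula, and $I(X;Y)=o(\alpha)$ for every $a$. By Claim \ref{claim: matrix}(1), $H(A_{\tau,\tau'}\mid X_\tau^m)=o(\alpha)$ for large $a$.
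\end{proof}

\subsection{The span of $y$}
Let $j\in[1,d]$ be the least integer with the following property. Along a subsequence there are $\tau_0\in\QQ$, $a_0>0$ and a random $j$-dimensional subspace $L\subseteq\RR^d$ such that $I(L;Y_{\tau_0}^{a_0\alpha})=o(\alpha)$ and the event
\[
\cS=\{\dist(y_{\tau_0},L)\le e^{-a_0\alpha}\}
\]
has probability bounded below. The subspace may be defined on an extension of the probability space. By minimality, for all $\tau$, all $a>0$ and every random subspace $L'$,
\begin{equation}\label{eq: NC}
\dim L'<j,\quad I(L';Y_\tau^{a\alpha})=o(\alpha)\quad\Longrightarrow\quad\text{whp }\dist(y_\tau,L')\ge e^{-o(\alpha)}.
\end{equation}
In particular, let $y^1,\dots,y^j$ be copies of $y_\tau$ such that each has mutual information $o(\alpha)$ with the preceding ones, at depth $a\alpha$. Then
\begin{equation}\label{eq: span}
\text{whp}\quad|y^1\wedge\dots\wedge y^j|\ge e^{-o(\alpha)}.
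\end{equation}

\begin{claim}\label{claim: sheets}
Let $a=a_0/5$. For $\tau\in[\tau_0-a/20,\tau_0]$ there are $j$-dimensional subspaces $L_\tau$, each a function of $y_\tau$ taking $e^{o(\alpha)}$ values, such that whp on $\cS$,
\[
\dist(y_\tau,L_\tau)\le e^{-a\alpha},\qquad\dist(A_{\tau,\tau'}L_\tau,L_{\tau'})\le e^{-a\alpha}.
\]
\end{claim}
\begin{proof}
Let $\tilde L$ be $L$ rounded to precision $e^{-3a_0\alpha/4}$ on $\cS$, and a dummy value off $\cS$. Draw $y^1,\dots,y^j$ independently given $(L,1_\cS)$. Together they have mutual information $o(\alpha)$ with $\tilde L$. By \eqref{eq: span}, whp on $\cS$ they determine it up to boundedly many choices. So $H(\tilde L)=o(\alpha)$.

Put $L^*_\tau=A_{\tau,\tau_0}^{-1}\tilde L$. By Claim \ref{claim: independent} it has mutual information $o(\alpha)$ with $Y_\tau^{a_0\alpha}$, and whp on $\cS$ it passes within $e^{-0.7a_0\alpha}$ of $y_\tau$. By the same argument, its rounding to precision $e^{-a_0\alpha/2}$ has entropy $o(\alpha)$. So this rounding lies whp in a fixed family of $e^{o(\alpha)}$ subspaces. Let $L_\tau$ be the member nearest to $y_\tau$.

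If $\dist(L_\tau,L_\tau^*)>e^{-a_0\alpha/4}$, then $y_\tau$ is exponentially close to a $(j-1)$-dimensional subspace determined by two members of the family. By \eqref{eq: NC} this has probability $o(1)$. The claim follows, since $A_{\tau,\tau'}$ distorts the Grassmannian by at most $e^{a_0\alpha/50+o(\alpha)}$.
\end{proof}

\begin{lemma}\label{lem: balance}
Let $\tau<\tau'$ be in the range of Claim \ref{claim: sheets}. Put $n=(\tau'-\tau)\alpha$, $m=a\alpha$ and $A=A_{\tau,\tau'}$, and let $J$ be the Jacobian of $A$ on $L_\tau$. Let $v$ be uniform in the $r$-ball of $L_\tau$, and let $\tilde Y$ be the cube of side $e^{-m}$ containing $\tilde y=e^{-n}A(y_\tau+v)$. Conditionally on any event $\cS'\subseteq\cS$ of probability bounded below,
\[
H(\tilde Y)\ge jm+2\EE\log J-o(\alpha),\qquad\text{and}\qquad\EE\log J\le o(\alpha).
\]
\end{lemma}
\begin{proof}
Drop the indices $\tau$ and $m$. Let $X^\perp$ consist of the cell, the subspace $L$, and the projection of $x$ to $\RR^d/L$ to precision $e^{-m}$. We first show that
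\begin{equation}\label{eq: saturation}
H(X\mid X^\perp)\ge jm-o(\alpha).
\end{equation}
The reverse bound holds in every atom of $X^\perp$. So it suffices to prove \eqref{eq: saturation} conditionally on the larger event $\dist(y,L)\le e^{-m}$, which depends only on $y$.

Define a chain $p^0,q^1,p^1,\dots,q^j,p^j$ as follows. Draw $p^0$. Given $p^{l-1}$, draw $q^l$ afresh with the same value of $(X,L)$. Put $p^l=u_{s_l}q^l$, with $s_l$ independent and uniform in $[0,r]$. All these points have the same law up to $o(1)$ in total variation. Whp they have the same cell and the same $L$, and then
\[
x(p^j)=x(p^0)+\sum_ls_l\,y(q^l)+O(e^{-m}).
\]
The point $q^l$ depends on the earlier points and on $s=(s_1,\dots,s_j)$ only through $(X,L)$, and $I(Y;X,L)=o(\alpha)$. Hence \eqref{eq: span} holds for the vectors $y(q^l)$. For the same reason, $s$ has mutual information $o(\alpha)$ with
\[
\mathcal D=\big(X(p^0),L(p^0),Y(q^1),\dots,Y(q^j)\big).
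\]
Whp $\mathcal D$ and $X(p^j)$ determine $s$ to precision $e^{-m+o(\alpha)}$, so $H(X(p^j)\mid\mathcal D)\ge jm-o(\alpha)$. On the other hand $H(X^\perp(p^j)\mid\mathcal D)=o(\alpha)$. This proves \eqref{eq: saturation}.

Now condition on $\cS'$. The vector $e^nAx$ has norm at most $e^{o(\alpha)}$. So, given $X^\perp$ and $A$, the vector $x$ lies within $O(e^{-m})$ of a $j$-dimensional ellipsoid of volume $e^{-jn+o(\alpha)}/J$, whose axes are longer than $e^{-m}$. With \eqref{eq: saturation} this gives
\[
H(A)\ge jn+\EE\log J-o(\alpha).
\]
By Claim \ref{claim: matrix}(2), $H(A\mid\tilde Y)=o(\alpha)$. Given $p$, the vector $\tilde y$ is uniform on an ellipsoid of volume $e^{-jn-o(\alpha)}J$. Therefore
\[
H(\tilde Y)\ge H(A)+jm-jn+\EE\log J-o(\alpha),
\]
which is the first assertion. The second follows because whp $\tilde y$ is within $e^{-m+o(\alpha)}$ of $L_{\tau'}$, so that $H(\tilde Y)\le jm+o(\alpha)$.
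\end{proof}

\subsection{Proof of Theorem \ref{thm: nondeg} when $j=d$}
Here $L_\tau=\RR^d$, the event $\cS$ holds whp, and we may take $\tau_0=0$ and $a$ as large as we like. Transport preserves volume on $V$, so $J=e^{o(\alpha)}$. By \eqref{eq: saturation} at $\tau=0$, the variable $X_0^m$ has entropy $dm-o(\alpha)$. By Lemma \ref{lem: balance} with $\tau'=0$, so does $\tilde Y$. Full entropy passes to smaller depths and to directions. By \eqref{eq: rank one}, the directions of $\tilde y$ and $y_0$ differ whp by at most $e^{-cn+o(\alpha)}$. Choosing $cn\geq3\alpha$, we get from Claim \ref{claim: independent} that $D(t_i,2\alpha)=o(\alpha)$. By \eqref{eq: transfer}, $D(0,\alpha)=o(\alpha)$.

Let $\varphi\in C_c^\infty(\cM^\circ)$, and extend it to the cone by scaling. Let $\bar\varphi$ be its average over $u_s$, $0\le s\le e^{\alpha/3}$. This function varies by $o(1)$ on cubes of side $e^{-\alpha}$. The representation $L^2(\lambda_\cM)$ has a spectral gap \cite{AG}, so $\bar\varphi$ has variance $O(e^{-c\alpha})$ for $\lambda_\cM$ by \cite{Ratner87}. Hence the set where $|\bar\varphi-\int\varphi\,d\lambda_\cM|>\varepsilon$ meets at most $e^{(2d-c)\alpha+o(\alpha)}$ of the cubes in $K_i$. Since $D(0,\alpha)=o(\alpha)$, whp $p$ avoids this set. By $U$-invariance, $\EE\varphi(p)=\int\varphi\,d\lambda_\cM$.

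Thus $\lambda_\cM$ is an average of the $U$-invariant measures $a_t\mu$. It is $U$-ergodic, so $\mu=\lambda_\cM$.

\subsection{The case $j<d$ is impossible}
Assume that $j<d$. All times below lie in $(\tau_0-a/20,\tau_0)$.

\begin{claim}\label{claim: isotropic}
Whp on $\cS$, the functional $\langle y_\tau,\cdot\rangle$ has norm at least $e^{-o(\alpha)}$ on $L_\tau$.
\end{claim}
\begin{proof}
Otherwise there are $b>0$ and $\cS'\subseteq\cS$, of probability bounded below, on which $L_\tau$ is within $e^{-b\alpha}$ of a subspace $L'$ with $y_\tau\in L'\subseteq y_\tau^\perp$. We may choose $L'$ as a function of the cell and $y_\tau$. Its Pl\"ucker vector is $y_\tau\wedge w$ with $w\in\bigwedge^{j-1}W$. Take $\tau'-\tau$ small compared to $b$. Transport multiplies the length of $y_\tau$ by $e^{n+o(\alpha)}$, and $\chi^-(\bigwedge^{j-1}W)\ge0$. By Lemma \ref{lem: growth}, $J\ge e^{n-o(\alpha)}$ whp on $\cS'$. This contradicts Lemma \ref{lem: balance}.
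\end{proof}

The \emph{height} of a subspace defined over $\bar\QQ$ is the logarithmic Weil height of its Pl\"ucker point. Below, implied constants and degree bounds depend only on $\cM$.

\begin{claim}\label{claim: closing}
For every small rational $\eta>0$, whp on $\cS$ the subspace $L_\tau$ is within $e^{-a\alpha/2}$ of a real algebraic subspace of bounded degree and height $O(\eta\alpha)$.
\end{claim}
\begin{proof}
Put $n=\eta\alpha$ and $A=A_{\tau-\eta,\tau}$. Use primes for time $\tau-\eta$, and no index for time $\tau$. Draw points $p^l,q^l$ for $1\le l\le j$, independently given $1_\cS$, $L$, $L'$ and the two cells. The conditioning variable has entropy $o(\alpha)$, so $I(p^l;q^l)=o(\alpha)$. We claim that whp on $\cS$,
\begin{equation}\label{eq: pairings}
|\langle y(p^l),y(q^l)\rangle|\ge e^{-o(\alpha)},\qquad|\langle x'(p^l),x'(q^l)\rangle|\ge e^{-o(\alpha)}.
\end{equation}
The first bound follows from Claim \ref{claim: isotropic}, and from \eqref{eq: NC} applied to $L\cap y(p^l)^\perp$. It holds for $y'$ as well.

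For the second bound, take two independent points in one cell. Along their horocycles, the pairing of the $x'$-coordinates is a polynomial in $(s_1,s_2)$. Its $s_1s_2$-coefficient is the pairing of the $y'$-coordinates. So, by $U$-invariance, the probability that the $y'$-pairing exceeds $e^{-b\alpha/2}$ while the $x'$-pairing is below $e^{-b\alpha}$ is at most $e^{-b\alpha/4}$. An event that is exponentially unlikely for independent points has probability $o(1)$ when the mutual information is $o(\alpha)$. This proves \eqref{eq: pairings}.

Put $\gamma_l=A(p^l)A(q^l)^{-1}$. By \eqref{eq: rank one}, $e^{-2n}\gamma_l$ is within $e^{-cn+o(\alpha)}$ of a matrix of rank one with image $\RR y(p^l)$. By \eqref{eq: pairings}, the trace of that matrix has size $e^{o(\alpha)}$. So $\gamma_l$ has a simple dominant real eigenvalue, with eigenline $\ell_l$ within $e^{-cn+o(\alpha)}$ of $\RR y(p^l)$. This line has bounded degree and height $O(n)$.

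The matrix $\gamma_l$ preserves $L$ up to an error $e^{-a\alpha+O(n)}$. So does the spectral projection onto $\ell_l$, which is a polynomial in $\gamma_l$ with coefficients $e^{O(n)}$. Apply the projection to the vector of $L$ nearest to $y(p^l)$. It follows that $\ell_l$ is within $e^{-a\alpha+O(n)}$ of $L$. By \eqref{eq: span}, $\ell_1+\dots+\ell_j$ is the required subspace.
\end{proof}

Now fix $\tau<\tau'$ with $\tau'-\tau$ small compared to $a$, and then $\eta$ small compared to $\tau'-\tau$. Put $n=(\tau'-\tau)\alpha$, $h=\eta\alpha$ and $A=A_{\tau,\tau'}$. Let $\hat L$ and $\hat L'$ be the algebraic approximations to $L_\tau$ and $L_{\tau'}$, chosen as functions of these subspaces. They have height $O(h)$. Whp on $\cS$, the subspaces $A\hat L$ and $\hat L'$ have height $O(n)$ and are within $e^{-a\alpha/2+O(n)}$ of each other. By Liouville's inequality, $A\hat L=\hat L'$.

We will show that whp on $\cS$,
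\begin{equation}\label{eq: special}
\kk=\QQ,\text{ and some }v\in\Lambda\setminus0\text{ has }|v|\le e^{O(h)}\text{ and }\|v^\perp\|\le e^{-cn+O(h)}.
\end{equation}
Such vectors have $e^{O(h)}$ labels. For small $\eta$, Proposition \ref{prop: isolation} then gives $\PP(\cS)\to0$, which is the desired contradiction. Below, $\sigma$ runs over the complex embeddings of a field of bounded degree that contains $\kk$ and over which $\hat L$ is defined. We apply Lemma \ref{lem: growth} to real and imaginary parts. Note that $\pi\hat L\neq0$, because $y_\tau$ is near $\hat L$.

\emph{Suppose that $\pi\hat L\ne\pi V$.} Let $w$ be the Pl\"ucker vector of $\pi\hat L$, normalized to have a coordinate equal to $1$. Then $1\le|w^\sigma|\le e^{O(h)}$. Since $Aw$ has height $O(h)$ and $A^{\pm1}$ have denominators $e^{o(\alpha)}$, we have $\prod_\sigma|A^\sigma w^\sigma|\le e^{O(h)}$. By Lemma \ref{lem: growth} each factor is at least $e^{-o(\alpha)}$, so each is at most $e^{O(h)}$. The hull acts semisimply on exterior powers of $\pi V^\sigma$. By \eqref{eq: positive} and Lemma \ref{lem: growth}, every $w^\sigma$ is within $e^{-cn+O(h)}$ of a vector fixed by the hull.

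By compactness, the hull then fixes a nonzero decomposable vector of the same degree, that is, it preserves a proper subspace. By Theorem \ref{thm: cocycle}(3), this forces $\kk=\QQ$, the rank to be at least two, and $\pi\hat L$ to have dimension or codimension two. By symplectic duality we may assume that $w\in\bigwedge^2\pi V$. Its primitive part is nonzero. Normalize this part to have a coordinate equal to $1$, take its trace to $\QQ$, and clear denominators. This gives \eqref{eq: special}.

\emph{Suppose that $\pi\hat L=\pi V$.} Choose a covector $w$ of height $O(h)$ that vanishes on $\hat L$ and has a coordinate equal to $1$. Its transport is the unique covector that vanishes on $\hat L'$ and agrees with $w$ on $Z$. So all the conjugates of the transport have norm at most $e^{O(h)}$. By \eqref{eq: positive} and Lemma \ref{lem: growth}, the hull has a nonzero fixed vector in every $(V^\sigma)^*$. By Theorem \ref{thm: cocycle}(3), $\kk=\QQ$ and the rank is one. Applying the lemma to $T^*$, we see that every $w^\sigma|_T$ has norm at most $e^{-cn+O(h)}$. Taking the trace and clearing denominators gives \eqref{eq: special} again.

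This completes the proof of Theorem \ref{thm: nondeg}. \qed

\section{Completion of the proof}\label{sec: end}
Let $\mu$ be as in Theorem \ref{thm: main}, with $\cM$ split. Write $p=q+w+v$ as in Theorem \ref{thm: projection}. The law of $q$ is $U$-invariant and ergodic, and its backward geodesics equidistribute for $\lambda_\cM$. So alternative (b) of Lemma \ref{lem: dichotomy} fails for it, for every $\cN\subsetneq\cM$. It is therefore non-degenerate, and $q\sim\lambda_\cM$ by Theorem \ref{thm: nondeg}. It remains to identify $w$ and $v$.

We use the following construction twice. Let $\nu$ be a probability measure on a vector space. For small $\varepsilon$, the polar of $\{\phi:\int\min(1,|\phi|)\,d\nu\le\varepsilon\}$ is a convex body in the span of the support of $\nu$. The covariance of the uniform measure on this body is a positive semidefinite tensor with the same span. It is equivariant under linear isomorphisms. For an invariant family of measures over an ergodic base, $\varepsilon$ can be taken constant.

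\subsection{The expanding part}
\begin{claim}
Almost surely $w=0$.
\end{claim}
\begin{proof}
Otherwise the conditional law of $\pi w$ given $q$ yields a nonzero, measurable, $U$-invariant, positive semidefinite section of $\operatorname{Sym}^2E$. By $U$-ergodicity such sections form a proper closed cone in a finite dimensional space. The group $\{a_t\}$ preserves this cone, so it has an eigenvector $Q$ there. Adding the image of $Q$ under $-\mathrm{Id}$, we may assume that $Q$ is invariant under $-\mathrm{Id}$.

Write the transport of $Q(q)$ to $a_tq$ as $e^{2\chi t}Q(a_tq)$. By recurrence, the vectors in the span of $Q$ have exponent $\chi$. The Gaussian measures with covariance $Q$ define a $B$-invariant measure on $\PP(E)$. By Lemma \ref{lem: exponent} and Theorem \ref{thm: cocycle}, $0<\chi<1$.

For $a\in\RR^2\setminus0$, choose $g$ with $ga=e_1$, and let $Q_q(a)$ be the transport of $Q(gq)$ to $q$. This is well defined by $U$-invariance. It is $G$-equivariant, even, and homogeneous of degree $2\chi$ in $a$. Pair $Q_q(a)$ with $Q_q(b)$ using the form induced by $\langle\cdot,\cdot\rangle$. For $(a,b)=(e_1,e_2)$ the result is an $a_t$-invariant function of $q$, hence a constant $\kappa$. So almost everywhere
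\[
\langle Q_q(a),Q_q(b)\rangle=\kappa\,|a\wedge b|^{2\chi}.
\]
The left side is a kernel of finite rank. The functions $|\cdot\wedge\,b|^{2\chi}$ for distinct directions $b$ are linearly independent, because each fails to be smooth exactly on $\RR b$. Thus $\kappa=0$.

The pairing of $\sum w_k^2$ with $\sum w_l'^2$ is $\sum\langle w_k,w_l'\rangle^2$. So the spans of $Q_q(a)$ and $Q_q(b)$ are orthogonal for almost all $a,b$. Their essential span is a nonzero isotropic $G$-invariant subbundle of $E$. This contradicts Theorem \ref{thm: cocycle}(2).
\end{proof}

\subsection{The neutral part}
\begin{claim}
The law of $(q,v)$ is invariant under $G$, acting by flat transport.
\end{claim}
\begin{proof}
The Hodge norm of $\pi v\in F$ is constant by ergodicity. The conditional moments of $\pi v$ given $q$ are $U$-invariant vectors in unitary representations of $G$, so they are $G$-invariant. Hence the law of $z=(q,\pi v)$ is $G$-invariant.

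Given $z$, the vector $v$ lies in an affine space over the trivial bundle $\tilde F\cap\ker\pi$. Its difference from the coordinatewise median of its conditional law is $U$-invariant, hence constant. So $v$ is a function of $z$. Now $\beta(g,z)=v(z)-v(gz)\in\ker\pi$ is a measurable cocycle that vanishes on $U$.

The function $\beta(a_t,\cdot)$ is $U$-invariant, so it equals $t\kappa$ for a constant vector $\kappa$. Conjugating $a_t$ to $a_{-t}$ by a rotation shows that $2t\kappa$ is bounded in probability. Thus $\kappa=0$. For a lower triangular unipotent $g$ we have $\beta(g,z)=\beta(a_tga_{-t},a_tz)$, which tends to zero in probability as $t\to\infty$. So $\beta=0$.
\end{proof}

The tensor attached to the conditional law of $v$ given $q$ is now $G$-invariant. The length of $v$ for this tensor is constant by ergodicity, so the conditional laws have compact support. Their moments are $G$-invariant sections of the bundles $\operatorname{Sym}^k\tilde F$. By Theorem \ref{thm: cocycle}(4) they take values in the vectors fixed by monodromy, and by ergodicity they are flat. So the conditional laws form a flat, monodromy invariant family with compact support. Monodromy is relatively compact on the span of the support, and by ergodicity the law is the Haar measure of one orbit closure $\cO$. Hence $\mu=\lambda_{\cM,\cO}$, which proves Theorem \ref{thm: main}. \qed

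\subsection{Proof of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor: strata}]
In genus two there are no zero exponents on $H^1$ \cite{Bainbridge}, so $F=0$ and $v\in\ker\pi$. In $\cH(2)$ also $\ker\pi=0$. In genus three, an affine manifold with a zero exponent on $H^1$ is a closed orbit \cite{Aulicino}, and then $Z=0$. In the remaining cases $\mu$ is carried by a closed invariant locus without rel. This locus contains $\cM$, so $Z=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: generic}]
Let $\cN\subsetneq\cM$ be closed and invariant. The backward geodesic returns to a compact subset of $\cM\setminus\cN$ with gaps $o(t)$, so $f_\cN(a_{-t}p)=e^{o(t)}$. The image under $a_{t_0}$ of the horocycle arc of length $e^{2t}$ from $p$ is $\{a_{t_0+t}u_sa_{-t}p:0\le s\le1\}$. By Proposition \ref{prop: EMM}(3), the mean of $f_\cN$ on it is eventually at most $2C$, for every $t_0$. So every limit of the horocycle averages is a non-degenerate probability measure, and Theorem \ref{thm: nondeg} applies. The last assertion follows from Chaika and Eskin \cite[Thm.~1.1]{CE}, who prove that the geodesic through almost every rotation of $p$ equidistributes in $\overline{Gp}$.
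\end{proof}

\appendix
\section{Proof of Proposition \ref{prop: isolation}}\label{app}
Let $R$ be the bundle in which the vectors $v^\perp$ lie. By \eqref{eq: positive}, $\chi^-(R)>0$. For $w\in R_p\setminus0$, let $\phi$ be the subharmonic function $\log\|w\|$ on the disc of $p$, and put $\psi(t)=\int_0^1\phi(a_tu_s)\,ds$. Since $\phi$ is Lipschitz, $\psi''+2\psi'=4\int_0^1\Delta\phi\,ds+O(e^{-2t})$. Therefore
\begin{equation}\label{eq: green}
\psi(\tau)-\psi(0)=2\int_0^\tau\!\!\int_0^1\Delta\phi(a_tu_s)\,ds\,dt+O(1).
\end{equation}
Let $\cN$ be the union of $\cM\setminus\cM^\circ$ and the set of $p$ at which $\phi$ is harmonic for some $w$. It is closed and invariant. It is proper, by \eqref{eq: green} and Lemma \ref{lem: growth} applied to $\lambda_\cM$. Put $f=f_\cN$, and let $P$ denote averaging over $a_\tau u_s$, $0\le s\le1$.

By real analyticity, the integral of $\Delta\phi$ over $0\le s,t\le1$ is bounded below when $p$ lies in a compact subset of $\cM\setminus\cN$. Tile the domain in \eqref{eq: green} by such boxes. By Proposition \ref{prop: EMM}(3), $\psi(\tau)-\psi(0)\to\infty$ uniformly on each set $\{f\le\ell\}$. At every point, $\psi(\tau)-\psi(0)\geq-C$. Also $P\log f\le\log f+\log(Ce^{-c\tau}+C/f)$. Choose $\ell$ and then $\tau$ large. Then $P$ decreases $\log(f/\|w\|)$ by at least one, everywhere. The increments of this function are bounded, so for all small $\delta>0$,
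\begin{equation}\label{eq: contraction}
P\big((f/\|w\|)^\delta\big)\le(1-\delta/2)(f/\|w\|)^\delta.
\end{equation}

By Proposition \ref{prop: EMM}(3), every $p$ is moved into a fixed compact subset of $\cM^\circ$ by an element of norm at most $Cf(p)^C$. So nonzero integer vectors in $\bigwedge^2\pi V$ or $(\pi V)^*$ have Hodge norm at least $cf(p)^{-C}$.

Let $v,v'$ have the same label. In rank one, $v-v'$ lies in $(\pi V)^*$ and has norm at most $\|v^\perp\|+\|v'^\perp\|$. In higher rank, the vectors fixed by the hull form a line on which the quadratic form is definite. So one of $v\pm v'$ has norm at most $2(\|v^\perp\|+\|v'^\perp\|)$. It follows that there is a function $\varepsilon(p)=cf(p)^{-C}$, independent of the label, such that at most two vectors with a given label have $\|v^\perp\|_p<\varepsilon(p)$.

Fix a label. Let $\Phi(p)$ be the sum of $(f(p)/\|v^\perp\|_p)^\delta$ over the nonzero ones among these vectors. A vector that is counted at $a_\tau u_sp$ but not at $p$ contributes at most $Cf(p)^{C\delta}$. For small $\delta$, \eqref{eq: contraction} gives
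\[
P\Phi\le(1-\delta/2)\Phi+Cf,
\]
with constants independent of the label.

The union of $\cN$ and $\{\Phi=\infty\}$ is closed and invariant. It is proper, because each equation $v^\perp=0$ cuts out a proper analytic subset of a chart. By non-degeneracy, for every $\kappa>0$ there is a set on which $\Phi$ and $f$ are bounded and which has mass at least $1-\kappa$ for all the measures $a_t\mu$. Restrict $a_{t-k\tau}\mu$ to this set and apply $k$ steps of the walk $P$. We obtain a measure that is at most $a_t\mu$ and has mass at least $1-\kappa$. For large $k$, the integrals of $\Phi$ and $f$ for it are at most a constant that depends neither on $\kappa$ nor on the label. Finally, $\|v^\perp\|^{-\delta}\le\Phi+Cf$ for every nonzero $v$ with our label. Markov's inequality completes the proof. \qed

\end{document}
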